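# The height of a random tree with arbitrary degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the height of a uniformly random tree with any prescribed degree sequence. If the tree has $n$ edges and $\sigma^2=\sum d_i(d_i-1)$, its height is $h+O(n/\sigma)$. Here $h$ is the first generation at which the branching process with the empirical offspring law has survival probability at most $1/\sigma$. There is no assumption on the degrees, the constants are absolute, and the error has exponential tails. The same holds for half the diameter of an unrooted tree. When $1\ll\sigma\ll n$ we find all limit laws, which shows that the error term is optimal. We deduce a necessary and sufficient condition for Gromov–Hausdorff–Prokhorov convergence, the height of conditioned critical Galton–Watson trees in the Cauchy domain of attraction without local regularity, and two conjectures of Donderwinkel and Khanfir on height times width.

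## 1. Introduction

### 1.1 Previous results

A critical Galton–Watson tree with finite variance, conditioned on size $n$, has height of order $\sqrt n$, with a known limit law [RS, FO, Al]. For offspring laws attracted to a stable law of index $\alpha\in(1,2]$ with norming $a_n$, Kersting [Ke] proved that the profile converges, with generation sizes of order $a_n$ on the time scale $n/a_n$. Duquesne [Du] proved convergence of the tree itself. In these cases the height is of the order of size divided by width. In general this is false [Ko, ADK].

A conditioned Galton–Watson tree, and more generally a simply generated tree, is uniform given its degrees. The general problem is therefore to find the height of a uniform tree with a given degree sequence. The strongest results I know are the following.

* Addario-Berry and Donderwinkel [AD] proved universal upper bounds. These are of order $\sqrt n$ when a positive fraction of the vertices do not have exactly one child.
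* Blanc-Renaudie [B1] proved Gromov–Prokhorov convergence to inhomogeneous continuum random trees (ICRTs) and gave a sufficient condition for Gromov–Hausdorff–Prokhorov (GHP) convergence. He also bounded the height above by a constant times an explicit integral, and conjectured that this bound is optimal up to constants and additive logarithms.
* Angtuncio and Uribe Bravo [AU] extended Kersting's profile theorem to a class of degree sequences.
* Donderwinkel and Khanfir [DK] proved $\mathbb P(\mathrm{Ht}\cdot\mathrm{Wd}>sn\log n)\le 230s^{-2/13}$ for the height and the width, and conjectured an exponential bound.
* Addario-Berry, Donderwinkel and Kortchemski [ADK] found the first-order asymptotics of the height for critical laws with $\alpha=1$, under the local assumption $\mu_j=L(j)/j^2$. As noted in [KR], it was unclear how to analyse these trees without such an assumption.

To my knowledge, the order of magnitude of the height was not known for general degree sequences. We find it, together with its fluctuations.

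### 1.2 The height law

Let $\mu$ be a *critical* offspring law, meaning that it has mean 1 and $\mu_1<1$. For $n\ge2$ put
$$g(u)=1-\sum_j\mu_j(1-u)^j,\qquad \rho(u)=n\,(u-g(u)),$$
$$q_k=g^{\circ k}(1),\qquad \tau(u)=\min\{k:q_k\le u\}.$$
Thus $q_k$ is the probability that the $\mu$-branching process survives $k$ generations.

A *degree sequence* is a vector $d=(d_1,\dots,d_n)$ of nonnegative integers with sum $n$. Set $d_{n+1}=d_{n+2}=0$. We treat two models together, indexed by $r$.

* $r=1$. The tree $T$ is uniform among rooted trees on $\{1,\dots,n+1\}$ in which $i$ has $d_i$ children, and $H$ is its height.
* $r=2$. The tree is uniform among unrooted trees on $\{1,\dots,n+2\}$ in which $i$ has degree $d_i+1$, and $H=\lfloor\text{diameter}/2\rfloor$.

Up to relabelling, this covers all possible degrees. Uniform plane trees with given degrees have the same law of shape as $T$. Put
$$\sigma^2=\sum_i d_i(d_i-1).$$
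If $\sigma=0$ the tree is a path, so we assume $\sigma>0$. Then $\sqrt2\le\sigma\le n$. Unless stated otherwise, $g,\rho,q,\tau$ refer to the empirical law $\frac1n\sum_{i\le n}\delta_{d_i}$, which is critical. Define
$$h=\tau(1/\sigma).$$
The letters $c,C$ denote positive absolute constants that may change from line to line.

**Theorem 1.** *For every degree sequence, both values of $r$, and all $x\ge0$,*
$$\mathbb P\Big(H>h+x\frac n\sigma\Big)\le Ce^{-cx},\qquad \mathbb P\Big(H<h-x\frac n\sigma\Big)\le C\exp(-ce^{x/6}).$$
*Moreover,*
$$|\mathbb EH-h|\le C\frac n\sigma,\qquad \operatorname{Var}H\le C\frac{n^2}{\sigma^2},\qquad ch\le \mathbb EH\le Ch .$$
*More precisely, for $1/\sigma\le u\le1$,*
$$\mathbb P\Big(\tau(u)-C\frac{nu}{\rho(u)}\le H\le\tau(u)+Cnu\Big)\ge1-Ce^{-c\rho(u)}.\tag{1}$$

The upper bound of [B1] is of order $n/\sigma+I$, where $I=\int_{1/\sigma}^1 n\,du/\rho(u)$. We shall see that
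$$h\ge c\,n/\sigma,\qquad h-1\le I\le 16h+64\log\sigma.\tag{2}$$
This confirms Blanc-Renaudie's conjecture as regards the order of the height.

### 1.3 Limit laws

Consider degree sequences, ordered so that $d_1\ge d_2\ge\cdots$, along which
$$\sigma\to\infty,\qquad \sigma/n\to0,\qquad d_i/\sigma\to\theta_i\quad(i\ge1).\tag{A}$$
Every sequence with $1\ll\sigma\ll n$ has a subsequence satisfying (A). Let $\theta_0^2=1-\sum_{i\ge1}\theta_i^2$. With independent unit Poisson processes $N_0,N_1,\dots$, put
$$R_\theta(t)=N_0(\theta_0^2t^2/2)+\sum_{i\ge1}(N_i(\theta_it)-1)_+,$$
$$\Psi(t)=\mathbb ER_\theta(t)=\theta_0^2t^2/2+\sum_{i\ge1}(e^{-\theta_it}-1+\theta_it).$$

**Theorem 2.** *Under (A), in distribution and with all moments,*
$$\frac\sigma n(H-h)\longrightarrow\int_0^\infty\Big(\frac1{r+R_\theta(t)}-\frac{\mathbf 1_{t>1}}{\Psi(t)}\Big)dt .$$
*The integral converges absolutely almost surely, and its law has no atoms.*

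No compactness assumption is needed. So $n/\sigma$ is the exact order of the fluctuations whenever $1\ll\sigma\ll n$, even when the height is much larger. When $\sigma$ is of order $n$, Theorem 1 says that $H-h$ is tight.

Let $\mathcal T_\theta$ be the ICRT given by the line-breaking construction [AP, B1].

**Theorem 3.** *Under (A), the following are equivalent.*

*(a) The metric spaces $(\sigma/n)T$ are tight in the Gromov–Hausdorff topology.*

*(b) For every $\varepsilon>0$, $\limsup\sigma q_{\lfloor\varepsilon n/\sigma\rfloor}<\infty$.*

*(c) $\mathcal T_\theta$ is compact, and $(\sigma/n)T$ with its uniform measure converges in law to $\mathcal T_\theta$ in the GHP topology.*

*Furthermore, for every $\theta$ the height of $\mathcal T_\theta$ has the law of $\int_0^\infty dt/(1+R_\theta(t))$.*

Condition (b) is strictly weaker than the sufficient condition of [B1], which amounts to $\lim_{y\to\infty}\limsup\sigma\int_{y/\sigma}^1du/\rho(u)=0$. For example, take $j$ vertices with $n/j$ children each, where $j\to\infty$ and $j\le\log n$. Then $q_k\le4j/(nk)$, so (b) holds. The integral condition fails because $\rho(u)\le nu$.

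For $\theta_0=1$, the last formula of Theorem 3 reads $\sum_k\sqrt{2\Gamma_k}/(k(k+1))$, where the $\Gamma_k$ are the arrival times of $N_0$. Its mean is $\sqrt{2\pi}$, the constant of [RS]. With $r=2$ one likewise recovers the diameter constant $\frac43\sqrt{2\pi}$ of [Sz].

### 1.4 Galton–Watson trees and the width

Theorem 1 applies to every simply generated tree conditionally on its degrees. The next result is stated in terms of the offspring law alone.

Let $\mu$ be critical, let $\xi_1,\xi_2,\dots$ be i.i.d. with law $\mu$, and let $S_k=\xi_1+\dots+\xi_k$. Let $T_n$ be the $\mu$-Galton–Watson tree conditioned to have $n$ edges, when this is possible. Put
$$K_n=\frac{\max_y\mathbb P(S_{\lfloor (n+1)/2\rfloor}=y)}{\mathbb P(S_{n+1}=n)}\ \ge1 .$$
Under Kersting's assumptions, $K_n$ is bounded by the local limit theorem.

**Theorem 4.** *(i) For every critical $\mu$ and all $u,\varepsilon\in(0,1]$,*
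$$\mathbb P\big(|\mathrm{Ht}(T_n)-\tau_\mu(u)|>C\varepsilon nu\big)\le CK_ne^{-c\rho_\mu(u)}+Ce^{-c\varepsilon^2\rho_\mu(u)}.$$

*(ii) Suppose that $\mu[x,\infty)=L(x)/x$ with $L$ slowly varying, and that the support of $\mu$ has greatest common divisor 1. Choose $a_n$ with $n\mu[a_n,\infty)\to1$, and put $b_n=n\int_{a_n}^\infty L(x)\,dx/x$ and $h_n=\tau_\mu(1/b_n)$. Then $\mathrm{Ht}(T_n)/h_n\to1$ in probability.*

*(iii) If moreover $\mu_j\sim L(j)/j^2$, then $\frac{b_n}n(\mathrm{Ht}(T_n)-h_n)$ converges in law to the sum of independent standard exponential and standard Gumbel variables.*

The width $\mathrm{Wd}$ of a rooted tree is the size of its largest generation.

**Theorem 5.** *For every degree sequence and all $s\ge1$,*
$$\mathbb P\big(\mathrm{Ht}(T)\,\mathrm{Wd}(T)>Cn(s+\sqrt s\log\sigma)\big)\le Ce^{-cs}.$$
*In particular, $\mathbb P(\mathrm{Ht}\cdot\mathrm{Wd}>sn\log n)\le Ce^{-cs}$ for all degree sequences and all simply generated trees with $n\ge2$ edges. Also, if $T_\mu$ is an unconditioned Galton–Watson tree, then*
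$$\sup_\mu\ \mathbb E\Big[\frac{\mathrm{Ht}(T_\mu)\mathrm{Wd}(T_\mu)}{\#T_\mu};\ \#T_\mu<\infty\Big]<\infty,$$
*where the supremum is over all offspring laws.*

The last two statements were conjectured in [DK, §1.3].

**Method.** We explore the tree from its leaves. A queue version of the Prüfer code, due to Deo and Micikevicius [DM], turns $H$ into the absorption time of the iterates of one random monotone function. That function is close to $g$. A solution of Abel's equation $V\circ g=V-1$ converts its errors into errors in time, and these are summable over all scales.

## 2. An exact recursion

Let $w$ be a uniformly random word of length $n$ in which the letter $i$ occurs $d_i$ times. Let $D(m)$ be the number of distinct letters among its last $m$ letters, and let $R(m)=m-D(m)$. Both $D$ and $R$ are nondecreasing. Define $M_0=n$ and, while $M_k\ge1$,
$$M_{k+1}=D(M_k)-r=M_k-r-R(M_k).\tag{3}$$

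**Lemma 6.** *The tree and the word can be coupled so that $H=\min\{k:M_k\le0\}$.*

*Proof.* We use the code of [DM], who observed that the diameter can be read from it. Place the leaves, in increasing order, in a first-in first-out queue. Repeat the following $n$ times: delete the vertex at the front, write down its parent, and append the parent to the queue if it has become a leaf. For $r=1$, a leaf is a vertex without children. For $r=2$, "parent" means the unique remaining neighbour. The letter $i$ is written $d_i$ times, and if $d_i\ge1$, then $i$ joins the queue when its last occurrence is written.

Conversely, any word with these letter counts determines the queue by the same rule. Attach the $t$-th vertex to leave the queue to the $t$-th letter. For $r=2$, also join the last two vertices. The queue never empties: after $t$ steps at most $n-t$ distinct letters remain, so at least $t+r$ vertices have entered it. Each deleted vertex is attached to one that enters the queue later, so the result is a tree. The two procedures are inverse to each other. Hence a uniform tree has a uniform code.

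Because the queue is first-in first-out, deletion proceeds in rounds: first all leaves, then all leaves of what remains, and so on. If $m\ge1$ letters remain at the start of a round, the current tree has $m+r$ vertices. Its non-leaves are exactly the $D(m)$ letters still to be written. By induction, $k$ rounds of leaf deletion leave $M_k+r$ vertices.

Each round lowers the height by 1 if $r=1$, and the diameter by 2 if $r=2$. The condition $M_k\le0$ means height 0, respectively diameter at most 1. ∎

Put $\kappa(a)=\min\{k:M_k\le na\}$. Each step of (3) decreases $M_k$ by at least 1, so
$$\kappa(a)\le H\le\kappa(a)+na.\tag{4}$$

## 3. Stability of the iteration

In this section $\mu$ is any critical law, and $\xi$ has law $\mu$. Put
$$\varphi_u(j)=ju-1+(1-u)^j,\qquad v(u)=\min\{\rho(u),ng(u)\}.$$
Then $\rho(u)=n\mathbb E\varphi_u(\xi)$.

**Lemma 7.** *The function $g$ is increasing and concave, and the following hold on $(0,1]$.*

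*(a) $0<\rho(u)\le nu$, the ratio $\rho(u)/u$ is nondecreasing, and $\rho(u)/u^2$ is nonincreasing.*

*(b) $\varphi_u(j)\ge\frac14ju\min\{1,(j-1)u\}$ for $j\ge1$.*

*(c) If $g(u)\ge u/4$, then $\rho(g(u))\ge\rho(u)/16$. Otherwise $\rho(g(u))\ge ng(u)/64$. In both cases $v(u)\le64\rho(g(u))$.*

*(d) For the empirical law of $d$, we have $\rho(u)\le\sigma^2u^2/2$ for all $u$, and $\rho(u)\ge\sigma u/6$ for $u\ge1/\sigma$.*

*Proof.* We have $\rho(0)=\rho'(0)=0$, and $\rho''(u)=n\mathbb E[\xi(\xi-1)(1-u)^{\xi-2}]$ is positive and nonincreasing on $(0,1)$. This gives concavity of $g$ and (a).

We use $1-(1-u)^j\ge\frac12\min\{1,ju\}$. Part (b) follows because, by concavity of the integrand,
$$\varphi_u(j)=j\int_0^u(1-(1-s)^{j-1})\,ds\ge\tfrac12ju\,(1-(1-u)^{j-1}).$$

The first case of (c) follows from (a). In the second, put $z=g(u)$ and $b=1/(4z)>1/u$. For $j\le b$ we have $j\le b\min\{1,ju\}$. Hence $\mathbb E[\xi;\xi\le b]\le 2bz=1/2$, and so $\mathbb E[\xi;\xi>b]\ge1/2$. For $j>b$ we have $j\ge2$ and $(j-1)z\ge1/8$, so (b) gives $\varphi_z(j)\ge jz/32$. Thus $\rho(z)\ge nz/64$.

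For (d), note that $\rho''\le\sigma^2$. Since $d_i-1\le\sigma$, on $[0,1/\sigma]$ we also have $\rho''\ge\sigma^2(1-1/\sigma)^{\sigma-1}\ge\sigma^2/e$. So $\rho(1/\sigma)\ge1/6$, and (a) finishes the proof. ∎

Fix $a\in(0,1]$ and define
$$V(u)=\frac{n(u-a)}{\rho(a)}\quad(u\le a),\qquad V(u)=1+V(g(u))\quad(a<u\le1).$$
This is well defined because the iterates of $g$ tend to 0. As $V(g(a))=-1$, the function $V$ is continuous. It is increasing, and continuously differentiable except at finitely many points. We claim that
$$V'(u)\le \frac{n}{\rho(\max\{u,a\})}.\tag{5}$$
This is clear for $u\le a$. Concavity gives $\rho(g(u))=n\big(g(u)-g(g(u))\big)\ge g'(u)\rho(u)$. For $u>a$, induction on the number of iterations needed to reach $[0,a]$ then gives
$$V'(u)=g'(u)V'(g(u))\le \frac{ng'(u)}{\rho(g(u))}\le \frac n{\rho(u)}.$$

Starting from $b\ge a$, exactly $\lceil V(b)\rceil$ iterations of $g$ are needed to reach $[0,a]$. Therefore $\tau(a)=\lceil V(1)\rceil$, and
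$$0\le\tau(a)-\tau(b)\le1+\int_a^b\frac{n\,du}{\rho(u)}\qquad(a\le b\le1).\tag{6}$$

**Lemma 8.** *Let $0<A\le\rho(a)$ and $x_0=1$. Suppose that, as long as $x_0,\dots,x_k>a$,*
$$n|x_{k+1}-g(x_k)|\le\tfrac1{50}A^{1/4}\max\{A,v(x_k)\}^{3/4}.$$
*Then $\kappa=\min\{k:x_k\le a\}$ satisfies*
$$|\kappa-\tau(a)|\le1+C\Big(\frac A{\rho(a)}\Big)^{1/4}\frac{na}{\rho(a)}.$$

*Proof.* We may assume $a<1$. For $k<\kappa$ put $y_k=\max\{g(x_k),a\}$, so that $y_k\le x_k$. Put also
$$\eta=(A/\rho(a))^{1/4},\qquad\eta_k=(A/\rho(y_k))^{1/4}\le\eta\,(a/y_k)^{1/4}\le1.$$
By Lemma 7(c), $\max\{A,v(x_k)\}\le64\rho(y_k)$. Hence
$$n|x_{k+1}-g(x_k)|\le\tfrac12\eta_k\rho(y_k).\tag{7}$$
In particular,
$$x_k-x_{k+1}\ge\frac{\rho(x_k)}{2n},\qquad |x_{k+1}-g(x_k)|\le \frac{y_k}2.\tag{8}$$
So the sequence decreases and $\kappa$ is finite.

Let $\epsilon_k=V(x_{k+1})-V(g(x_k))$. By (8), every $u$ between $x_{k+1}$ and $g(x_k)$ has $\max\{u,a\}\ge y_k/2$. Since $\rho(y_k/2)\ge\rho(y_k)/4$, (5) and (7) give $|\epsilon_k|\le2\eta_k$.

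By (8) and Lemma 7(a), for each $j\ge0$ the number of $k$ with $x_k\in(2^ja,2^{j+1}a]$ is at most
$$1+\frac{2n2^ja}{\rho(2^ja)}\le\frac{3na}{\rho(a)}.$$
Also $x_{k+1}\le\frac32y_k$. Summing over the dyadic intervals,
$$E:=\sum_{k<\kappa}|\epsilon_k|\le2\eta\Big(1+\sum_{k=1}^{\kappa-1}\Big(\frac{3a}{2x_k}\Big)^{1/4}\Big)\le C\eta\frac{na}{\rho(a)}.$$

Finally, $V(x_j)=V(1)-j+\sum_{k<j}\epsilon_k$ for $j\le\kappa$, and $V(x_\kappa)\le0<V(x_{\kappa-1})$. Thus $V(1)-E\le\kappa<V(1)+1+E$. Compare this with $\tau(a)=\lceil V(1)\rceil$. ∎

## 4. Proof of Theorem 1

**Lemma 9.** *For a fixed degree sequence, the following holds with $K=1$:*
$$\mathbb P\big(|D(m)-ng(m/n)|\ge t\big)\le CK\exp\Big(-\frac{ct^2}{v(m/n)+t}\Big)\qquad(0\le m\le n,\ t>0).\tag{9}$$

*Proof.* Give the $d_i$ copies of each letter $i$ independent uniform labels in $[0,1]$, and form the word in decreasing order of labels. (A similar device is used in [B1].) Let $B_i(u)$ count the copies of $i$ with label at most $u$. These are independent $\mathrm{Bin}(d_i,u)$ variables. Their sum $B(u)$ is independent of the word, and
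$$D(B(u))=\sum_i\mathbf 1_{B_i(u)\ge1},\qquad R(B(u))=\sum_i(B_i(u)-1)_+ .\tag{10}$$
The two sums have means $ng(u)$ and $\rho(u)$.

We claim that every summand $Y$ in (10) satisfies
$$\mathbb Ee^{\lambda(Y-\mathbb EY)}\le e^{C\lambda^2\mathbb EY}\qquad(|\lambda|\le1).$$
For indicators this is standard. Let $Y=(B-1)_+$ with $B\sim \mathrm{Bin}(j,u)$, so that $\mathbb EY=\varphi_u(j)$.

If $ju\le2$, Lemma 7(b) gives
$$\mathbb E[Y^2e^Y]\le\mathbb E[B(B-1)e^{B-1}]\le e^5j(j-1)u^2\le8e^5\,\mathbb EY.$$
The claim follows from $e^z\le1+z+z^2e^{|z|}$.

If $ju>2$, then $\mathbb EY\ge ju/2$. Take an independent copy $(B',Y')$. Jensen's inequality and $|Y-Y'|\le|B-B'|$ give
$$\mathbb Ee^{\lambda(Y-\mathbb EY)}\le\mathbb E\cosh\lambda(Y-Y')\le\mathbb E\cosh\lambda(B-B')\le e^{2ju(\cosh\lambda-1)},$$
and the claim follows again.

By Chernoff's bound, each sum in (10) deviates from its mean $F$ by at least $t$ with probability at most $2e^{-ct^2/(F+t)}$.

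Take $u=m/n$. Then $m$ is a median of $B(u)$ [JS]. By monotonicity and independence, each one-sided tail probability of $D(m)$ is at most twice that of $D(B(u))$, and likewise for $R$. Since $D(m)-ng(u)=\rho(u)-R(m)$, we may use the better of the two bounds. ∎

We state the main estimate in a form that also allows random degrees.

**Proposition 10.** *Let $g,\rho,v,\tau$ belong to any critical law. Suppose that a random word of length $n$ satisfies (9) for some $K\ge1$. Then for $a\in(0,1]$ and $0<A\le\rho(a)$,*
$$\mathbb P\Big(|\kappa(a)-\tau(a)|>1+C\Big(\frac A{\rho(a)}\Big)^{1/4}\frac{na}{\rho(a)}\Big)\le CKe^{-cA}.$$

*Proof.* We may assume $A\ge300$. Let $(Y(m),F(m))$ be either $(D(m),ng(m/n))$ or $(R(m),\rho(m/n))$. In both cases $Y$ and $F$ are nondecreasing. Group the indices $m$ according to $j=\lfloor F(m)\rfloor$, and set
$$t_j=\tfrac1{100}A^{1/4}\max\{A,j\}^{3/4}\ge3.$$
By (9), $|Y-F|<t_j$ at the first and last index of every group, except with probability
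$$CK\sum_{j\ge0}\exp\big(-c\sqrt{A\max\{A,j\}}\big)\le CKe^{-cA}.$$
On this event, monotonicity gives $|Y-F|+r\le t_j+3\le2t_j$ throughout each group.

The quantity $|Y-F|$ is the same for the two choices of $(Y,F)$. Therefore, for all $m$,
$$|D(m)-r-ng(m/n)|\le\tfrac1{50}A^{1/4}\max\{A,v(m/n)\}^{3/4}.$$
Apply Lemma 8 to $x_k=M_k/n$. ∎

*Proof of Theorem 1 and (2).* Apply Proposition 10 with $a=u$ and $A=\rho(u)$. Together with (4) and $1/6\le\rho(u)\le nu$, this gives (1).

Put $u=z/\sigma$ with $1\le z\le\sigma$. By Lemma 7(d) and (6),
$$\rho(u)\ge \frac z6,\qquad \frac{nu}{\rho(u)}\le \frac{6n}\sigma,\qquad 0\le h-\tau(u)\le(1+6\log z)\frac n\sigma .$$
So (1) gives, with probability at least $1-Ce^{-cz}$,
$$h-(C+6\log z)\frac n\sigma\le H\le h+Cz\frac n\sigma .$$
For $z>\sigma$ these inequalities hold deterministically, since $0\le H\le n$ and
$$h\le(1+6\log\sigma)\,n/\sigma.\tag{11}$$
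The two tail bounds follow, and with them the bounds on $|\mathbb EH-h|$ and $\operatorname{Var}H$.

To get $ch\le\mathbb EH\le Ch$, it now suffices to show that both $h$ and $\mathbb EH$ are at least $cn/\sigma$. On $[0,\sqrt2/\sigma]$ we have $\rho\le1$. Hence $q_k\ge g^{\circ k}(\sqrt2/\sigma)\ge\sqrt2/\sigma-k/n$, which gives $h\ge(\sqrt2-1)n/\sigma$. For $m=\lfloor n/\sigma\rfloor\ge1$,
$$\mathbb P(R(m)\ge1)\le\binom m2\frac{\sigma^2}{n(n-1)}\le\frac12 .$$
If $R(m)=0$, monotonicity in (3) gives $H\ge m/2$. So $\mathbb EH\ge n/(8\sigma)$.

The bound $h-1\le I$ is a case of (6). For the other bound on $I$, cover $[1/\sigma,1]$ by the intervals $[q_{k+1},q_k]$ with $k<h$. By Lemma 7(a,c), either such an interval contributes at most 16 to $I$, or $n/\rho(s)\le64/s$ throughout it. ∎

## 5. Proof of Theorem 2

**Step 1: the repeats.** For fixed $i$, the process $B_i(t/\sigma)$ converges to $N_i(\theta_it)$. Choose $j\to\infty$ so slowly that $\sum_{i\le j}d_i(d_i-1)/\sigma^2\to\sum_{i\ge1}\theta_i^2$. The bound
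$$\mathbb E(B_i(t/\sigma)-1)_+\le \frac{d_i(d_i-1)t^2}{2\sigma^2}$$
shows that the terms $i\le j$ of the second sum in (10) converge to $\sum_i(N_i(\theta_it)-1)_+$, together with their total mean.

For $i>j$ we have $d_i/\sigma\to0$ uniformly. Both $\mathbb P(B_i(t/\sigma)\ge2)$ and $\mathbb E(B_i(t/\sigma)-1)_+$ are then $(1+o(1))d_i(d_i-1)t^2/(2\sigma^2)$. By the Poisson limit theorem, the sum of these terms converges to $N_0(\theta_0^2t^2/2)$.

Now $B(t/\sigma)\sim tn/\sigma$ in probability, $R$ is monotone, and $R_\theta$ has no fixed discontinuity. Hence
$$R(\lfloor tn/\sigma\rfloor)\to R_\theta(t),\qquad \rho(t/\sigma)\to\Psi(t).\tag{12}$$
The first convergence is in finite-dimensional distributions, and the second is locally uniform.

Passing to the limit in Lemmas 7(d) and 9 gives, for $t\ge1$,
$$\Psi(t)\ge t/6,\qquad \mathbb P(|R_\theta(t)-\Psi(t)|>s)\le Ce^{-cs^2/(\Psi(t)+s)}.$$
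Splitting according to whether $R_\theta(t)\ge\Psi(t)/2$, we obtain
$$\mathbb E\Big|\frac1{r+R_\theta(t)}-\frac1{\Psi(t)}\Big|\le C\Psi(t)^{-3/2}\le Ct^{-3/2}.$$
So the integral in Theorem 2 converges absolutely.

**Step 2: the last rounds.** Fix $y>0$, let $a\sim y/\sigma$, and put $m=\lfloor na\rfloor$ and $b=r+R(m)$. By (12), $b$ is tight. Monotonicity of $D$ gives $m-b\le M_{\kappa(a)}\le m$.

The set $\{1,\dots,m\}$ splits into at most $b$ intervals on which $R$ is constant, and all steps of (3) from this set have size at most $b$. On each interval, the number of steps is therefore its length divided by the step size, up to $O(b)$. So from any starting point in $[m-b,m]$, absorption takes
$$\sum_{j=1}^m\frac1{r+R(j)}+O(b^2)$$
steps. Since $n/\sigma\to\infty$, (12) and monotonicity yield
$$\frac\sigma n\big(H-\kappa(a)\big)\to\int_0^y\frac{dt}{r+R_\theta(t)}\quad\text{in law}.\tag{13}$$

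**Step 3: the deterministic orbit.** The numbers $z_k=\sigma q_k$ satisfy $z_{k+1}=z_k-(\sigma/n)\rho(z_k/\sigma)$. By monotonicity of $g$, they enter $[0,z]$ at $z-o(1)$. So (12) gives, for $1\le y<z$,
$$\frac\sigma n\big(\tau(y/\sigma)-\tau(z/\sigma)\big)\to\int_y^z\frac{dt}{\Psi(t)}.\tag{14}$$

**Step 4: the earlier rounds.** For $36\le y\le\sigma$, Proposition 10 with $A=\sqrt y$ gives
$$\mathbb P\Big(|\kappa(y/\sigma)-\tau(y/\sigma)|>1+Cy^{-1/8}\frac n\sigma\Big)\le Ce^{-c\sqrt y}.\tag{15}$$
Write
$$H-h=\big(H-\kappa(y/\sigma)\big)+\big(\kappa(y/\sigma)-\tau(y/\sigma)\big)-\big(\tau(1/\sigma)-\tau(y/\sigma)\big).$$
Apply (13), (15) and (14) to the three terms, and then let $y\to\infty$. This proves convergence in law. The tail bounds of Theorem 1 give convergence of moments.

If $\theta_1>0$, condition on all arrival times except the second one of $N_1$. That time has a conditional density, and the limit is strictly increasing in it. So the limit has no atoms. If $\theta_1=0$, use the first arrival time of $N_0$ instead. ∎

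## 6. Proof of Theorem 3

Let $\mathcal T_\theta[y]$ be the tree obtained by running the line-breaking construction up to total length $y$. We use the following known facts.

1. Under (A), the cut points and glue points of the Foata–Fuchs construction of $T$, multiplied by $\sigma/n$, converge in law to those of $\mathcal T_\theta$ [B1, Proposition 2.3].
2. Suppose that $\theta_0>0$ or $\sum\theta_i=\infty$. Then $(\sigma/n)T\to\mathcal T_\theta$ in the Gromov–Prokhorov sense [B1, Theorem 1.1], and the measure on $\mathcal T_\theta$ has full support [B2, Theorem 3.1]. Moreover, $\mathcal T_\theta$ is compact if $\int^\infty dt/(t\Psi'(t))<\infty$ [B2, Theorem 3.3].

Let $T[m]$ be the subtree left in the encoding of Lemma 6 when $m$ edges remain. Given the first $n-m$ letters, the last $m$ letters are in uniform order. They form the code of $T[m]$, with its leaves ordered as in the queue. So $T[m]$ is a uniform tree whose nonzero degrees are the letter counts among $m$ letters of a uniform word.

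The tree built from the first $m$ letters in the Foata–Fuchs bijection, closed off by a leaf, has the same description. The two trees therefore have the same law as unlabelled rooted trees. By fact 1,
$$\frac\sigma nT[\lfloor yn/\sigma\rfloor]\to\mathcal T_\theta[y]\tag{16}$$
in law, in the rooted Gromov–Hausdorff topology.

The height of $T[m]$ is the absorption time of (3) started from $m$. By Step 2 above, $\mathcal T_\theta[y]$ has height distributed as $\int_0^ydt/(1+R_\theta(t))$. Letting $y\to\infty$ proves the last assertion of the theorem, because every $\theta$ arises under (A). Indeed, as $s\to\infty$, take degrees $\lfloor\theta_is\rfloor$ for a slowly growing number of indices, $\lfloor\theta_0^2s^2/2\rfloor$ twos, $s^2$ ones, and the required number of zeros.

Condition (b) is equivalent to
$$\lim_{y\to\infty}\limsup\frac\sigma n\tau(y/\sigma)=0.\tag{17}$$
Clearly (c) implies (a).

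**(a) implies (b).** Fix $\varepsilon>0$ and put $k=\lceil\varepsilon n/\sigma\rceil$. By tightness there is $P$ such that, with probability at least $3/4$, the space $(\sigma/n)T$ has diameter at most $P$ and no $\varepsilon$-separated set of more than $P$ points. Work on this event.

Suppose $H>k$. Each leaf of the tree left after $k$ rounds has a descendant in $T$ at distance $k$. After rescaling, these descendants are $\varepsilon$-separated. That tree therefore has at most $P$ leaves, and so $M_k\le P^2n/\sigma$.

Whether or not $H>k$, we get $\kappa(y/\sigma)\le k$ for $y\ge P^2$. For large $y$, (15) gives $\limsup(\sigma/n)\tau(y/\sigma)\le\varepsilon+Cy^{-1/8}$. This proves (17).

**(b) implies (c).** By (14) and (17), $\int^\infty dt/\Psi(t)<\infty$. Thus $\Psi$ is not bounded by a linear function, so $\theta_0>0$ or $\sum\theta_i=\infty$. Since $t\Psi'(t)\ge\Psi(t)$, fact 2 shows that $\mathcal T_\theta$ is compact.

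Every vertex of $T$ is within distance $\kappa(y/\sigma)$ of $T[\lfloor yn/\sigma\rfloor]$. So (15), (16) and (17) give Gromov–Hausdorff convergence to $\mathcal T_\theta$, and hence GHP tightness.

Let $(X,\nu)$ be a subsequential GHP limit. We have just shown that $X$ has the law of $\mathcal T_\theta$ as a metric space. By fact 2, $(\operatorname{supp}\nu,\nu)$ has the law of $\mathcal T_\theta$ as a measured metric space. For rational $\varepsilon>0$, consider the maximal number of points at mutual distances greater than $\varepsilon$. It has the same law for $X$ as for its subset $\operatorname{supp}\nu$, so the two numbers are equal almost surely. This forces $X=\operatorname{supp}\nu$ and identifies the limit. ∎

## 7. Proof of Theorem 4

Subscripts $\mu$ and $d$ distinguish the offspring law from the empirical law of $T_n$.

### Part (i)

By the cycle lemma, the degrees of $T_n$ are distributed, as a multiset, as $\xi_1,\dots,\xi_{n+1}$ conditioned on $S_{n+1}=n$. Thus
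$$ng_d(u)=\sum_{i\le n+1}\big(1-(1-u)^{\xi_i}\big).$$
Without conditioning, the summands lie in $[0,1]$ and have mean $g_\mu(u)$. Their variance is at most $g_\mu(u)$. By Jensen's inequality and Lemma 7(a), it is also at most
$$\mathbb E(1-u)^{2\xi}-(1-u)^2=\rho_\mu(2u-u^2)/n\le4\rho_\mu(u)/n.$$

Split the indices into two halves. Under the conditioning, each half has density at most $K_n$ with respect to the i.i.d. law. Bernstein's inequality for each half gives
$$\mathbb P\big(n|g_d(u)-g_\mu(u)|\ge t\big)\le CK_n\exp\Big(-\frac{ct^2}{v_\mu(u)+t}\Big).\tag{18}$$
The extra summand shifts the mean by at most 1, which is absorbed in the constants.

If $n|g_d(u)-g_\mu(u)|\le t/2$, then $v_d(u)\le v_\mu(u)+t/2$. So (18), together with Lemma 9 conditionally on $d$, shows that (9) holds for the law $\mu$ with $K=K_n$.

Write $\bar\rho=\rho_\mu(u)$. We may assume $\varepsilon^2\bar\rho\ge2$, since otherwise the claim is trivial. Then $1\le nu/\bar\rho\le\varepsilon nu$. By Proposition 10 and (18), outside an event of probability $CK_ne^{-c\bar\rho}$,
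$$|\kappa(u)-\tau_\mu(u)|\le C\varepsilon nu\qquad\text{and}\qquad\rho_d(u)\ge\bar\rho/2 .$$

Condition on any $d$ with $\rho_d(u)\ge\bar\rho/2$. By Lemma 7(a), $\rho_d(s)\ge(s/u)^2\bar\rho/2$ for $s\le u$. Apply Proposition 10 for this $d$ at $a=u$ and at $a=\varepsilon u$, and use (4) and (6). Outside conditional probability $Ce^{-c\varepsilon^2\bar\rho}$,
$$0\le H-\kappa(u)\le C\varepsilon nu+\tau_d(\varepsilon u)-\tau_d(u)\le C\varepsilon nu+1+\frac{2nu}{\varepsilon\bar\rho}\le C\varepsilon nu .$$
This proves (i).

### Part (ii)

In the rest of this section, implicit constants may depend on $\mu$. Let $\ell(x)=\int_x^\infty L(s)\,ds/s$. We use these standard facts ([BGT]; see [KR, §§2.3 and 3]).

* The function $\ell$ is slowly varying, $\ell\to0$, and $\ell/L\to\infty$.
* $u-g_\mu(u)\sim u\,\ell(1/u)$ as $u\to0$.
* For some $e_n$ with $n-e_n\sim b_n$, the variables $(S_n-e_n)/a_n$ converge to a 1-stable law. Its density $p$ is bounded, continuous and positive on $\mathbb R$.

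Gnedenko's local limit theorem [GK, §50] gives
$$\sup_y\big|a_n\mathbb P(S_n=y)-p((y-e_n)/a_n)\big|\to0.\tag{19}$$

Put $\lambda=b_n/a_n\sim\ell(a_n)/L(a_n)$. Then $\lambda\to\infty$ and $\lambda=a_n^{o(1)}$. Fix $J$. By Potter's bounds, $L(x)\le2\lambda^{1/2}L(a_n)$ on $[a_n\lambda^{-J},a_n\lambda^J]$ for large $n$. So $\ell(x)\sim\ell(a_n)$ uniformly on this interval. Consequently, uniformly for $1\le t\le\lambda^J$,
$$\rho_\mu(t/b_n)\sim t,\qquad h_n-\tau_\mu(t/b_n)=(1+o(1))\frac n{b_n}\log t+O(1).\tag{20}$$
The second relation holds because, in this range, $g_\mu$ multiplies its argument by $1-(1+o(1))b_n/n$. As $J$ is arbitrary,
$$(n/b_n)\log\lambda=o(h_n).\tag{21}$$

**Claim:** $\log K_n=O(\log^2\lambda)$.

The numerator of $K_n$ is $O(1/a_n)$, so we need a lower bound on $\mathbb P(S_{n+1}=n)$. We cover the deficit $z_0=n-e_n$ by a few large summands.

Call an integer sequence $(x_1,\dots,x_j)$ *greedy* if, with $z_i=z_{i-1}-x_i$, we have
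$$z_{i-1}>a_n\ \text{ and }\ z_{i-1}/2<x_i\le z_{i-1}\quad(1\le i\le j),\qquad z_j\le a_n .$$
Its length is at most $j_*=\lceil\log_2(z_0/a_n)\rceil=O(\log\lambda)$. By Potter's bounds, $n\mu(z/2,z]\ge\lambda^{-2}$ for $a_n\le z\le z_0$ and large $n$. Induction on the number of remaining steps gives
$$\sum_{\text{greedy}}\ \prod_i n\mu_{x_i}\ge\lambda^{-2j_*}.$$

Call a summand *large* if it exceeds $a_n/2$. For $|n'-n|=O(\log\lambda)$, (19) also holds for $S_{n'}$, with the same norming. By Markov's inequality,
$$\mathbb P(S_{n'}=y,\text{ more than }N\text{ large summands})\le\frac{n'\,\mathbb P(\xi_1>a_n/2)}N\max_{y'}\mathbb P(S_{n'-1}=y'),$$
which is $O(1/(Na_n))$. So there are constants $N$ and $\gamma>0$ such that, for all integers $y\in[e_n,e_n+a_n]$,
$$\mathbb P(S_{n'}=y,\text{ at most }N\text{ large summands})\ge\gamma/a_n .$$

On the event $S_{n+1}=n$, let $Z$ count the ordered tuples of distinct indices whose values form a greedy sequence, with at most $N$ other summands large. Off this event let $Z=0$. For a greedy tuple of length $j$, the other summands must add up to $e_n+z_j\in[e_n,e_n+a_n]$. Hence
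$$\mathbb EZ\ge2^{-j_*}\lambda^{-2j_*}\gamma/a_n .$$
All terms of a greedy sequence are large, so always $Z\le j_*(N+j_*)^{j_*}$. Therefore $\mathbb P(S_{n+1}=n)\ge e^{-O(\log^2\lambda)}/a_n$, proving the claim.

Now apply (i) with $u=B(\log\lambda)^2/b_n$ and $\varepsilon=x/\log\lambda$. Here $x$ is fixed, and $B\ge2$ is a constant so large that $K_ne^{-c\rho_\mu(u)}\to0$. By (20) and (21), $\tau_\mu(u)\sim h_n$ and $\varepsilon nu=o(h_n)$. The exceptional probability is at most $o(1)+Ce^{-cx^2}$. Letting $x\to\infty$ proves (ii).

### Part (iii)

Under the local assumption, [KR, Theorem 21] shows that the degree multiset of $T_n$ is within $o(1)$ in total variation of $\{\xi_1,\dots,\xi_n,n-S_n\}$ conditioned on $S_n\le n$. This event has probability tending to 1. We may therefore work with the latter model.

In it, $(n-S_n)/b_n\to1$ and $\sum_{i\le n}\xi_i^2/b_n^2\to0$ in probability. The second limit follows from $n\mathbb E\min\{1,\xi_1^2/b_n^2\}=O(nL(b_n)/b_n)\to0$. So (A) holds in probability, with $\sigma/b_n\to1$ and $\theta_1=1$.

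In this model $ng_d(u)$ differs by at most 1 from a sum of $n$ i.i.d. terms, conditioned on an event of probability at least $1/2$. The proof of (18) thus gives (9) for $\mu$ with $K=2$. By Proposition 10 and (20), the bound (15) holds for large $n$ with $b_n,\tau_\mu$ in place of $\sigma,\tau$.

Combine this with (13) and (20), as in Step 4 of Section 5. The limit in law of $\frac{b_n}n(\mathrm{Ht}(T_n)-h_n)$ is
$$\lim_{y\to\infty}\Big(\int_0^y\frac{dt}{\max\{1,N_1(t)\}}-\log y\Big)=E_0+\lim_{m\to\infty}\Big(\sum_{k=1}^m\frac{E_k}k-\log m\Big),$$
where $E_0,E_1,\dots$ are the interarrival times of $N_1$. The sum $\sum_{k=1}^mE_k/k$ has the law of the maximum of $m$ independent standard exponentials. So the last limit is standard Gumbel. ∎

## 8. Proof of Theorem 5

**Lemma 11.** *For $1/\sigma\le u\le1$, we have $\mathbb P(\mathrm{Wd}(T)>C\rho(u)/u)\le Ce^{-\rho(u)}$.*

*Proof.* Order the children of each vertex uniformly at random. Let $Q$ be the breadth-first walk, which starts at 1, has increments "number of children minus one", and ends at 0. Every generation size is a value of $Q$ [Ke, §2].

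By the cycle lemma, the degrees in breadth-first order are a cyclic shift of $(d_{\pi(i)})_{i\le n+1}$, with $\pi$ a uniform permutation. Put
$$X_j=\sum_{i\le j}\Big(1-d_{\pi(i)}-\frac1{n+1}\Big),$$
so that $X_0=X_{n+1}=0$. Then $\mathrm{Wd}(T)\le1+\max X-\min X$. By time reversal, $-\min X$ has the law of $\max X$.

Let $J=\lfloor(n+1)/2\rfloor$. For $j\le J$, the conditional mean of $X_J$ given the first $j$ increments is $\frac{n+1-J}{n+1-j}X_j$. For $j\ge J$, its conditional mean given the increments after time $j$ is $\frac JjX_j$. Both factors are at least $1/3$. Doob's inequality, applied to the two martingales, gives
$$\mathbb P(\max X>3x)\le2e^{-\lambda x}\,\mathbb Ee^{\lambda X_J}\qquad(\lambda,x>0).$$

Take $e^{-\lambda}=1-s$ with $s=u/2$. Sampling without replacement has smaller exponential moments than sampling with replacement [Ho, Theorem 4]. Therefore
$$\mathbb Ee^{\lambda X_J}\le\Big(\frac1{n+1}\sum_{i\le n+1}(1-s)^{d_i-1}\Big)^J=\Big(1+\frac{\rho(s)+s}{(1-s)(n+1)}\Big)^J\le e^{\rho(u)+1}.$$
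Choose $x=4\rho(u)/u$, and use $\lambda\ge u/2$ and $\rho(u)/u\ge1/6$. ∎

*Proof of Theorem 5.* The tree has $\rho(1)+1$ leaves. So if $s\ge\rho(1)$, then $\mathrm{Ht}\cdot\mathrm{Wd}\le2sn$ deterministically.

Otherwise choose $u$ with $\rho(u)=s$. By Lemma 7(d), $u\ge\sqrt{2s}/\sigma$. By (1) and Lemma 11, outside probability $Ce^{-cs}$,
$$\mathrm{Ht}(T)\,\mathrm{Wd}(T)\le(h+Cnu)\frac{Cs}u\le C\sigma h\sqrt s+Cns .$$
With (11), this is the first assertion. The second follows from $\sigma\le n$ and by averaging over the degrees. (For a path the product equals $n$.)

For the last assertion, recall that a Galton–Watson tree conditioned to be finite is an almost surely finite Galton–Watson tree with mean at most 1. It suffices to treat such trees. By the first assertion, the conditional mean of $\mathrm{Ht}\cdot\mathrm{Wd}/\#T_\mu$ given the degrees is at most $C\log(2+\sigma)$. So it is enough to prove $\mathbb P(\sigma>x)\le3/x$ for $x\ge1$.

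The walk $Q$, stopped at 0, is a nonnegative supermartingale started from 1. Hence $\mathbb P(\max Q>x)\le1/x$. Its squared increments add up to $\sigma^2+1$. The function $\Phi(y)=x^2-(x-y)_+^2$ is nonnegative, nondecreasing and concave on $[0,\infty)$, and
$$\Phi(y')\le\Phi(y)+\Phi'(y)(y'-y)-(y'-y)^2\mathbf 1_{y,y'\le x}.$$
Summing along the walk and taking expectations gives $\mathbb E[\sigma^2;\max Q\le x]\le\Phi(1)\le2x$. Thus $\mathbb P(\sigma>x)\le1/x+2/x$. ∎

## References

[AD] L. Addario-Berry, S. Donderwinkel. Random trees have height $O(\sqrt n)$. *Ann. Probab.* 52 (2024). arXiv:2201.11773.

[ADK] L. Addario-Berry, S. Donderwinkel, I. Kortchemski. Critical trees are neither too short nor too fat. arXiv:2311.06163.

[Al] D. Aldous. The continuum random tree III. *Ann. Probab.* 21 (1993).

[AP] D. Aldous, J. Pitman. Inhomogeneous continuum random trees and the entrance boundary of the additive coalescent. *Probab. Theory Related Fields* 118 (2000).

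[AU] O. Angtuncio, G. Uribe Bravo. On the profile of trees with a given degree sequence. arXiv:2008.12242.

[BGT] N. Bingham, C. Goldie, J. Teugels. *Regular Variation*. Cambridge University Press, 1987.

[B1] A. Blanc-Renaudie. Limit of trees with fixed degree sequence. arXiv:2110.03378.

[B2] A. Blanc-Renaudie. Compactness and fractal dimensions of inhomogeneous continuum random trees. arXiv:2012.13058.

[DM] N. Deo, P. Micikevicius. A new encoding for labeled trees employing a stack and a queue. *Bull. Inst. Combin. Appl.* 34 (2002).

[DK] S. Donderwinkel, R. Khanfir. Tight universal bounds on the height times the width of random trees. arXiv:2501.00458.

[Du] T. Duquesne. A limit theorem for the contour process of conditioned Galton–Watson trees. *Ann. Probab.* 31 (2003).

[FO] P. Flajolet, A. Odlyzko. The average height of binary trees and other simple trees. *J. Comput. System Sci.* 25 (1982).

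[GK] B. Gnedenko, A. Kolmogorov. *Limit Distributions for Sums of Independent Random Variables*. Addison-Wesley, 1954.

[Ho] W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58 (1963).

[JS] K. Jogdeo, S. Samuels. Monotone convergence of binomial probabilities and a generalization of Ramanujan's equation. *Ann. Math. Statist.* 39 (1968).

[Ke] G. Kersting. On the height profile of a conditioned Galton–Watson tree. Preprint, 1998; arXiv, 2011.

[Ko] I. Kortchemski. Limit theorems for conditioned non-generic Galton–Watson trees. *Ann. Inst. Henri Poincaré Probab. Stat.* 51 (2015).

[KR] I. Kortchemski, L. Richier. Condensation in critical Cauchy Bienaymé–Galton–Watson trees. *Ann. Appl. Probab.* 29 (2019). arXiv:1804.10183.

[RS] A. Rényi, G. Szekeres. On the height of trees. *J. Austral. Math. Soc.* 7 (1967).

[Sz] G. Szekeres. Distribution of labelled trees by diameter. *Combinatorial Mathematics X*, Lecture Notes in Math. 1036 (1983).
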